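\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{mainthm}{Theorem~\ref{thm:density}}
\newtheorem*{rigidthm}{Theorem~\ref{thm:rigid}}
\newtheorem*{fieldthm}{Theorem~\ref{thm:fields}}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{exm}{Example}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
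\newcommand{\gp}{\mathfrak p}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\eps}{\varepsilon}

\title[On the frequency of $2$-Selmer ranks]{On the frequency of $2$-Selmer ranks of elliptic curves and hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Poonen and Rains predict that a proportion of order $2^{-r(r-1)/2}$ of the
elliptic curves over $\QQ$, ordered by height, has $2$-Selmer rank $r$. We prove
that the proportion is at least $2^{-O(r^2)}$. The same holds for Jacobians of
odd degree hyperelliptic curves of any genus, and in any congruence family. We
also show that their distribution is the only one that can be common to all
congruence families, and that over every number field a positive proportion of
elliptic curves has rank zero.
\end{abstract}

\maketitle

\section*{Introduction}

Fix $g\ge1$ and put $n=2g+1$. A curve of genus $g$ over $\QQ$ which is elliptic,
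or hyperelliptic with a marked rational Weierstrass point, has a unique equation
\[
  y^2=f(x)=x^n+c_2x^{n-2}+\dots+c_n
\]
where $f\in\ZZ[x]$ has discriminant $\Delta(f)\ne0$ and no prime $p$ satisfies
$p^{2k}\mid c_k$ for all $k$. Let $\cF$ be the set of these polynomials, ordered
by the height $H(f)=\max|c_k|^{1/k}$. The number of them with $H(f)<X$ is
asymptotic to a constant times $X^a$, where
\[
  a=2+3+\dots+n=2g^2+3g .
\]
By a \emph{congruence family} we mean a non-empty subset of $\cF$ defined by
conditions on the coefficients modulo some integer. Such a set has positive
density. Write $J_f$ for the Jacobian of the curve and
$s(f)=\dim_{\FF_2}\Sel_2(J_f)$.

Poonen and Rains \cite{PR} conjectured that $s(f)=r$ holds with density
\begin{equation}\label{eq:PR}
  \rho_r=\prod_{j\ge0}(1+2^{-j})^{-1}\prod_{j=1}^r\frac{2}{2^j-1}
  \asymp 2^{-r(r-1)/2}.
\end{equation}
The evidence comes from moments. The average size of $\Sel_2$ is $3$ for $g=1$
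\cite{BS1} and at most $3$ in every genus \cite{BG}, and for $g=1$ the second
moment is at most $15$ \cite{BSS}. These facts are compatible with $s(f)$ being
bounded outside a set of density zero. That large ranks have positive density is
recorded as an expectation in the survey \cite{Ell}.

There are two classical sources of large $2$-Selmer groups. The first is the
class group of $\QQ[x]/(f)$. Building on \cite{BK}, Barrera Salazar, Pacetti and
Tornar\'ia \cite{BPT} showed that, for $g=1$ and under local hypotheses, a narrow
version of this group determines $s(f)$ up to $1$. However, the $2$-rank of class
groups of cubic fields is not known to be unbounded. The second source is
twisting by primes at which those hypotheses fail. The distribution of Selmer
ranks among the twists of one curve is well understood \cite{HB,SD,Ka,KMR2,Sm}.
Those results use primes that are large in terms of the curve, and the twists so
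obtained form a set of density zero in $\cF$.

Here we control twists by primes that stay bounded while the height of the curve
tends to infinity. This gives a lower bound with the same Gaussian shape as
\eqref{eq:PR}.

\begin{mainthm}
Let $\cG\subset\cF$ be a congruence family. There is a constant $C$ such that,
for every $r\ge0$, the set of $f\in\cG$ with $s(f)=r$ has lower density at least
\[
  2^{-(a-\frac12)r^2-C(r+1)\log(r+2)} .
\]
\end{mainthm}

It follows that the $k$-th moment of $|\Sel_2|$ grows at least like $2^{ck^2}$ for
some $c>0$ (Corollary~\ref{coro:moments}), as the conjecture requires. The method
also recovers the exact constants in \eqref{eq:PR} from a purely qualitative
assumption.

\begin{rigidthm}
Suppose that for each $r\ge0$ the condition $s(f)=r$ has a density in every
congruence family, and that this density does not depend on the family. Then it
equals $\rho_r$.
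\end{rigidthm}

A simpler form of the argument works over any base field. For $K=\QQ$ the next
statement is due to Bhargava and Shankar \cite{BS2}.

\begin{fieldthm}
Let $K$ be a number field. When elliptic curves over $K$ are ordered by height,
those with finite $2^\infty$-Selmer group, and hence those of rank zero, have
positive lower density.
\end{fieldthm}

The idea is the following. Twisting by a suitable prime $p$ raises the Selmer
rank by one if the whole Selmer group is locally trivial at $p$, and lowers it by
one otherwise. This step is due to Mazur and Rubin \cite{MR}, and to Yu \cite{Yu}
in higher genus. Its description as a Markov chain comes from \cite{SD,KMR2},
where the transition probabilities are supplied by Chebotarev's theorem. That
theorem says nothing about bounded primes. We replace it by the local
equidistribution of Selmer elements proved by Bhargava and Gross, which Poonen
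and Stoll \cite{PS} used at a single prime to study rational points. It concerns
one Selmer element at a time. When it is applied at many primes at once, it shows
that for most curves \emph{every} non-zero Selmer element is locally trivial at
very nearly half of these primes. Orthogonality of characters then controls the
whole group (Theorem~\ref{thm:walk}).

We do not prove the conjecture of Poonen and Rains. The densities are not shown to
exist, and our exponent $a-\frac12$ is larger than the predicted $\frac12$. The
curves of large Selmer rank that we produce have additive reduction, so we obtain
nothing about large class groups.

Section~\ref{s:local} describes the image of the Kummer map and the effect of
twisting by one prime. Section~\ref{s:small} proves the result on twists by small
primes. Section~\ref{s:appl} deduces the three theorems above, and
Section~\ref{s:examples} specializes them to elliptic curves and compares them
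with the bounds of \cite{BPT}.

\section{The Kummer map of a twist}\label{s:local}

The results of this section are known in substance (see \cite{MR,KMR1,Yu}). We
prove them in the form that we need.

Let $K$ be a number field and let $J$ be the Jacobian of a curve $y^2=f(x)$, with
$f\in K[x]$ monic and separable of degree $n$. For $d\in K^\times$ put
$f_d(x)=d^nf(x/d)$. The Jacobian $J^d$ of $y^2=f_d(x)$ is the quadratic twist of
$J$ by $d$, and we identify $J^d[2]$ with $M=J[2]$. For a place $v$, let
\[
  L_v(d)\subset H^1(K_v,M)
\]
be the image of $J^d(K_v)/2J^d(K_v)$ under the Kummer map. Then $\Sel_2(J^d)$
consists of the $\alpha\in H^1(K,M)$ with $\res_v\alpha\in L_v(d)$ for all $v$.

The space $L_v(d)$ is its own orthogonal complement for the local Tate pairing.
If $v$ is finite and odd, both $L_v(d)$ and the unramified subgroup
$H^1_{\ur}(K_v,M)$ have the same dimension as $M(K_v)$. That dimension is one
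less than the number of irreducible factors of $f$ over $K_v$.

\begin{lemma}\label{lemma:quadratic}
There are quadratic forms $q_v:H^1(K_v,M)\to\QQ/\ZZ$, independent of $d$, such
that:
\begin{enumerate}[(i)]
\item $q_v(\alpha+\beta)-q_v(\alpha)-q_v(\beta)$ is the Tate pairing of $\alpha$
  and $\beta$;
\item $q_v$ vanishes on $L_v(d)$ for every $d$;
\item $\sum_vq_v(\res_v\alpha)=0$ for every $\alpha\in H^1(K,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point at infinity gives a symmetric theta divisor $\Theta$ defined over $K$.
The theta group of $\cO(2\Theta)$ is a central extension of $M$ by $\mathbb G_m$.
Let $q_v$ be its connecting map to $\mathrm{Br}(K_v)\subset\QQ/\ZZ$. Properties
(i) and (iii), and (ii) for $d=1$, are proved in \cite[\S4]{PR}.

The twisting isomorphism $J^d\to J$ over $\bar K$ matches the theta divisors, so
it identifies the two theta groups. Its Galois conjugates differ from it by
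$\pm1$. Since $\cO(2\Theta)$ is totally symmetric, $-1$ acts trivially on its
theta group \cite[\S2]{Mu}. The identification is therefore Galois equivariant,
and $J^d$ gives the same forms as $J$. This proves (ii) for all $d$.
\end{proof}

\begin{defi}
A finite odd place $v$ is \emph{mild} if the curve has an equation $y^2=h(x)$
over $K_v$ with $h\in\cO_v[x]$ monic of degree $n$ and $\ord_v\Delta(h)\le1$. It
is \emph{special} if $h$ can be chosen so that its reduction is separable and has
exactly two irreducible factors.
\end{defi}

\subsection{The case of a mild place}

\begin{lemma}\label{lemma:mild}
If $v$ is mild and $d$ is a unit at $v$, then $L_v(d)=H^1_{\ur}(K_v,M)$.
\end{lemma}

\begin{proof}
As $\ord_v\Delta(h_d)\le1$, the ring $\cO_v[x]/(h_d)$ is a maximal order, hence
regular. So the Weierstrass model $y^2=h_d(x)$ is regular. Its special fibre is
geometrically integral because $n$ is odd. The N\'eron model of $J^d$ thus has
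connected special fibre \cite[\S9.5]{BLR}, and $J^d(K_v^{\ur})$ is $2$-divisible.
Hence $L_v(d)\subset H^1_{\ur}(K_v,M)$, and the dimensions agree.
\end{proof}

\subsection{The case of a special place}

\begin{lemma}\label{lemma:special}
Let $v$ be special. Then $H^1(K_v,M)$ has dimension $2$, and $q_v$ vanishes on
exactly two of its lines: the line $U_v=H^1_{\ur}(K_v,M)$ and a second line
$T_v$. If $\ord_vd=0$ then $L_v(d)=U_v$, and if $\ord_vd=1$ then $L_v(d)=T_v$.
\end{lemma}

\begin{proof}
Here $M(K_v)=\{0,P\}$ has order $2$, which gives the dimensions. The case
$\ord_vd=0$ is Lemma~\ref{lemma:mild}.

Suppose that $\ord_vd=1$. Since $J$ has good reduction, some element of inertia
acts on $J^d[2^\infty]$ as $-1$. So $J^d(K_v^{\ur})$ has no point of order $4$,
and the Kummer class of $P$ is ramified. Thus $L_v(d)\ne U_v$.

Let $u$ and $t$ generate $U_v$ and $L_v(d)$. Then $q_v(u)=q_v(t)=0$. As $U_v$ is
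its own orthogonal complement, $u$ and $t$ pair non-trivially, so
$q_v(u+t)\ne0$. Hence these are the only two lines on which $q_v$ vanishes. In
particular the second one does not depend on $d$.
\end{proof}

\begin{prop}\label{prop:step}
Let $S$ be a finite set of places such that every place outside $S$ is mild. Let
$\pi_1,\dots,\pi_m,\pi$, with $m\ge0$, generate distinct special primes outside
$S$, and suppose that $\pi$ is a square in $K_v$ for all $v\in S$. Put
$d=\pi_1\cdots\pi_m$. Then
\[
  \dim\Sel_2(J^{d\pi})-\dim\Sel_2(J^d)=
  \begin{cases}
    +1&\text{if }\res_\pi\Sel_2(J^d)=0,\\
    -1&\text{otherwise.}
  \end{cases}
\]
\end{prop}

\begin{proof}
We have $L_v(d)=L_v(d\pi)$ for all $v\ne\pi$. For $v\in S$ this holds because
$\pi$ is a local square. For $v\mid d$ it follows from Lemma~\ref{lemma:special},
and for the remaining places from Lemma~\ref{lemma:mild}.

Let $R\subset H^1(K,M)$ be the group cut out by these conditions, with no
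condition at $\pi$. Let $Z$ and $W$ be the kernel and the image of $\res_\pi$ on
$R$. By Poitou--Tate duality $W$ is its own orthogonal complement, so it is a
line. By Lemma~\ref{lemma:quadratic}, $q_\pi$ vanishes on $W$. Hence $W=U_\pi$ or
$W=T_\pi$.

If $W=U_\pi$, then $\Sel_2(J^d)=R$ and $\Sel_2(J^{d\pi})=Z$. If $W=T_\pi$, then
$\Sel_2(J^d)=Z$ and $\Sel_2(J^{d\pi})=R$. Since $\dim R=\dim Z+1$, the result
follows.
\end{proof}

\section{$2$-Selmer groups and small primes}\label{s:small}

We return to $K=\QQ$ and the family $\cF$. Call an odd prime $p$ \emph{special
for $f$} if $f$ modulo $p$ is separable with exactly two irreducible factors. In
that case $J_f(\QQ_p)/2J_f(\QQ_p)$ has order $2$, and we get a character
\[
  \chi_p:\Sel_2(J_f)\to\{\pm1\},\qquad
  \chi_p(\alpha)=1\iff\res_p\alpha=0 .
\]

Suppose that $p\nmid 2n$. A proportion at least $\kappa=1/(4g)$ of the monic
polynomials of degree $n$ over $\FF_p$ is the product of a linear factor and an
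irreducible factor of degree $2g$. By translating $x$, the same is true for those
of trace zero. So in a congruence family whose modulus is prime to $p$, the prime
$p$ is special with density at least $\kappa$. These events are independent for
finitely many such primes.

We use two results from the geometry of numbers.

\begin{thm}[Bhargava--Gross]\label{thm:BG}
Let $\cG$ be a congruence family, let $\Sigma$ be a finite set of primes that are
special for all $f\in\cG$, and let $(e_p)\in\{\pm1\}^\Sigma$. The average of
\[
  \#\{\alpha\in\Sel_2(J_f)\smallsetminus\{0\}\;:\;
  \chi_p(\alpha)=e_p\text{ for all }p\in\Sigma\}
\]
over $f\in\cG$ with $H(f)<X$ has limit superior at most $2\cdot2^{-|\Sigma|}$ as
$X\to\infty$.
\end{thm}

This is the upper bound in \cite[Theorems 12.2 and 12.4]{BG}. The second of those
theorems is written for one place. It holds for finitely many places at once, as
noted in \cite[\S8]{PS}: the non-zero Selmer elements are counted by a product of
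local masses, and prescribing $\chi_p$ halves the mass at $p$. We never use the
matching lower bound, which needs a further uniformity estimate (see the
introduction of \cite{BSW2}). Taking $\Sigma$ empty shows that, for $r\ge1$,
\begin{equation}\label{eq:markov}
  \{f\in\cG: s(f)\ge r\}\text{ has upper density at most }\frac{2}{2^r-1}
  \text{ in }\cG .
\end{equation}

\begin{lemma}\label{lemma:tail}
The set of $f\in\cF$ such that $\ell^2\mid\Delta(f)$ for some prime $\ell>Y$ has
upper density $O(1/Y)$.
\end{lemma}

\begin{proof}
Consider first all monic integral polynomials of degree $n$ and height less than
$X$, with no condition on the trace. There are $O(X^{a+1})$ of them. By
\cite[Theorem 1.5]{BSW1}, only $o(X^{a+1})$ have discriminant divisible by the
square of a prime $\ell>X^{1/2}$. For $\ell\le X^{1/2}$, the condition
$\ell^2\mid\Delta$ holds on a proportion $O(\ell^{-2})$ of the classes modulo
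$\ell^2$. So the primes $Y<\ell\le X^{1/2}$ account for $O(X^{a+1}/Y)$
polynomials.

Now the map $(f,t)\mapsto f(x+t)$ is injective on $\cF\times\ZZ$ and preserves
discriminants. If $H(f)<X$ and $|t|\le X$, the image has height $O(X)$. Dividing
by the number of values of $t$ gives the lemma.
\end{proof}

The next lemma is our substitute for Chebotarev's theorem. Note that a prime not
dividing $d$ is special for $f_d$ exactly when it is special for $f$.

\begin{lemma}\label{lemma:balanced}
Let $\cG$ be a congruence family, $d$ a positive square-free integer, $\Pi$ a
non-empty finite set of primes not dividing $d$, and $t>0$. Consider the
$f\in\cG$ such that all primes dividing $d$ are special for $f$, and
\[
  \Bigl|\sum_{\substack{p\in\Pi\\ p\text{ special for }f}}\chi_p(\alpha)\Bigr|>t
\]
for some non-zero $\alpha\in\Sel_2(J_{f_d})$. They have upper density at most
$4\exp(-t^2/(2|\Pi|))$ in $\cG$.
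\end{lemma}

\begin{proof}
For $\Sigma\subset\Pi$, let $\cG_\Sigma$ be the set of $f\in\cG$ for which all
primes dividing $d$ are special and the special primes in $\Pi$ are exactly those
of $\Sigma$. These sets are disjoint, so it suffices to prove the bound inside
each of them. We may assume that $\cG_\Sigma$ and $\Sigma$ are non-empty.

The polynomial $f_d$ has coefficients $d^kc_k$. For $f\in\cG_\Sigma$ it lies in
$\cF$, because no prime dividing $d$ divides all the $c_k$. The map
$f\mapsto f_d$ is a bijection from $\cG_\Sigma$ onto a congruence family, and it
multiplies all heights by $d$. It therefore preserves averages, and we may apply
Theorem~\ref{thm:BG} to its image.

By Hoeffding's inequality, the proportion of vectors $(e_p)\in\{\pm1\}^\Sigma$
with $|\sum e_p|>t$ is at most $2\exp(-t^2/(2|\Pi|))$. Summing
Theorem~\ref{thm:BG} over these vectors bounds the average number of offending
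$\alpha$ by $4\exp(-t^2/(2|\Pi|))$.
\end{proof}

Define transition probabilities on the non-negative integers by
\[
  P(r,r+1)=2^{-r},\qquad P(r,r-1)=1-2^{-r},
\]
and $P(r,r')=0$ in all other cases. Given positive integers $Q$ and $B$, put for
$j\ge1$
\[
  x_j=B\,4^jj^7,\qquad
  \Pi_j=\{p\text{ prime}\;:\;x_j<p\le2x_j,\ p\equiv1\ (\mathrm{mod}\ Q)\},
\]
and $N_j=|\Pi_j|$. The sets $\Pi_j$ are pairwise disjoint. Let $\Pi_j(f)$ be the
set of primes in $\Pi_j$ that are special for $f$.

\begin{thm}\label{thm:walk}
Let $\cG$ be a congruence family and $0<\eps<1$. There are integers $s_0$, $Q$
and $B$, with $Q$ a multiple of the modulus of $\cG$ and $N_j\ge4^j$ for all $j$,
that have the following property. For every $m\ge1$, all $f\in\cG$ outside a set
of upper density at most $\eps$ in $\cG$ satisfy:
\begin{enumerate}[(i)]
\item $s(f)\le s_0$, and $\ell^2\nmid\Delta(f)$ for all primes $\ell\nmid Q$;
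\item $|\Pi_j(f)|\ge\kappa N_j/2$ for all $j\le m$;
\item for all $k\le m$ and all $r_0,\dots,r_k\ge0$ with $r_0=s(f)$, the
  proportion of tuples $(p_1,\dots,p_k)\in\Pi_1(f)\times\dots\times\Pi_k(f)$ with
  \[
    s(f_{p_1\cdots p_j})=r_j\qquad(1\le j\le k)
  \]
  lies between $1-\eps$ and $1+\eps$ times $\prod_{j=1}^kP(r_{j-1},r_j)$.
\end{enumerate}
\end{thm}

The sets $\Pi_j$ depend neither on $f$ nor on $m$. The error in (iii) is
relative, so the statement applies to very unlikely paths as well.

\begin{proof}
By \eqref{eq:markov} and Lemma~\ref{lemma:tail}, we can choose $s_0$ and $Q$ so
that (i) fails on a set of upper density at most $\eps/2$. We take $Q$ divisible
by $8n$ and by the modulus of $\cG$. Let $S$ consist of $\infty$ and the primes
dividing $Q$. Every prime $p\equiv1\pmod Q$ is a square in $\QQ_v$ for all
$v\in S$.

Below, $\gamma_1$ and $\gamma_2$ are positive constants independent of $B$, $j$
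and $m$. For $B\ge3$ we have $\log x_j\le5j\log B$. So for large $B$ the prime
number theorem in progressions gives
\begin{equation}\label{eq:Nj}
  N_j\ge \gamma_1\frac{B}{\log B}\,4^jj^6\ge4^j\qquad(j\ge1).
\end{equation}
Put
\[
  \eta_j=\frac{\eps}{4j^2},\qquad t_j=\eta_j\,\kappa N_j\,2^{-s_0-j}.
\]

For each $j\le m$ we discard two sets. The first consists of the $f$ with
$|\Pi_j(f)|<\kappa N_j/2$. By independence and Hoeffding's inequality, its
density is at most $\exp(-\kappa^2N_j/2)$.

The second consists of the $f$ for which the inequality
\begin{equation}\label{eq:balanced}
  \Bigl|\sum_{p\in\Pi_j(f)}\chi_p(\alpha)\Bigr|\le t_j
\end{equation}
fails for some $d=p_1\cdots p_{j-1}$ with $p_i\in\Pi_i(f)$ and some non-zero
$\alpha\in\Sel_2(J_{f_d})$. There are at most
$N_1\cdots N_{j-1}\le x_j^{\,j}\le\exp(5j^2\log B)$ possible values of $d$. By
\eqref{eq:Nj} we have $t_j^2/(2N_j)\ge \gamma_2j^2B/\log B$. We apply
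Lemma~\ref{lemma:balanced} to each $d$. All the discarded sets together then have
upper density at most
\[
  \sum_{j\ge1}\left(\exp\Bigl(-\frac{\kappa^2N_j}{2}\Bigr)
  +4\exp\Bigl(j^2\Bigl(5\log B-\frac{\gamma_2B}{\log B}\Bigr)\Bigr)\right).
\]
We fix $B$ so large that this sum is at most $\eps/2$.

Let $f$ satisfy (i) and lie in none of the discarded sets. It satisfies (ii), and
it remains to prove (iii). By (i), Proposition~\ref{prop:step} applies to $f$ and
the primes in the sets $\Pi_j(f)$. Fix $j\le m$ and $d=p_1\cdots p_{j-1}$ with
$p_i\in\Pi_i(f)$. Put $r=s(f_d)$, so that $r\le s_0+j-1$.

Let $\theta$ be the proportion of $p\in\Pi_j(f)$ for which $\chi_p$ is trivial on
$\Sel_2(J_{f_d})$. By orthogonality of characters,
\[
  \theta=2^{-r}\Bigl(1+\sum_{\alpha\ne0}\frac{1}{|\Pi_j(f)|}
  \sum_{p\in\Pi_j(f)}\chi_p(\alpha)\Bigr).
\]
By (ii) and \eqref{eq:balanced}, each of the $2^r-1$ terms with $\alpha\ne0$ has
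absolute value at most $\eta_j2^{1-s_0-j}\le\eta_j2^{-r}$. Hence
\[
  |\theta-2^{-r}|\le\eta_j\,2^{-r}(1-2^{-r}).
\]
By Proposition~\ref{prop:step}, $s(f_{dp})$ equals $r+1$ for a proportion
$\theta$ of the primes $p\in\Pi_j(f)$, and equals $r-1$ for the rest. So for every
$r'$, the proportion with $s(f_{dp})=r'$ lies between $(1-\eta_j)P(r,r')$ and
$(1+\eta_j)P(r,r')$. Multiplying over $j\le k$ and using $\sum\eta_j<\eps/2$
gives (iii).
\end{proof}

\section{Application to densities}\label{s:appl}

\begin{thm}\label{thm:density}
Let $\cG\subset\cF$ be a congruence family. There is a constant $C$ such that,
for every $r\ge0$, the set of $f\in\cG$ with $s(f)=r$ has lower density at least
\[
  2^{-(a-\frac12)r^2-C(r+1)\log(r+2)} .
\]
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:walk} with $\eps=1/6$ and $m=r+1$. The integers $Q$ and
$B$ do not depend on $r$. Let $\mathcal A$ be the set of $f\in\cG$ that satisfy
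(i)--(iii) and have $s(f)\le1$. By \eqref{eq:markov}, its lower density in $\cG$
is at least $1-\frac23-\frac16=\frac16$.

Let $f\in\mathcal A$ and consider the monotone path from $s(f)$ to $r$. Its length
$k$ satisfies $r-1\le k\le r+1$, and the product of its transition probabilities
is at least $2^{-r(r-1)/2-1}$. By (ii) and (iii), there are at least
\[
  N=\frac56\,2^{-r(r-1)/2-1}\prod_{j\le r-1}\frac{\kappa N_j}{2}
\]
integers $d=p_1\cdots p_k$, with $p_j\in\Pi_j(f)$, such that $s(f_d)=r$. Each of
them is at most
\[
  D=\prod_{j\le r+1}2x_j .
\]
Each is also congruent to $1$ modulo $Q$, so $f_d\in\cG$.

Distinct pairs $(f,d)$ give distinct polynomials $f_d$. Indeed
$\Delta(f_d)=d^{\,n(n-1)}\Delta(f)$, so by (i) the integer $d$ is the product of
the primes $\ell\nmid Q$ with $\ell^2\mid\Delta(f_d)$.

If $H(f)<X/D$ then $H(f_d)<X$. Hence the set where $s=r$ has lower density at
least $\frac16ND^{-a}$ in $\cG$. Finally, $N_j\ge4^j$ and $x_j=B4^jj^7$ give
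\[
  \log_2N\ge\tfrac12r^2-O(r+1),\qquad
  \log_2D\le r^2+O\bigl((r+1)\log(r+2)\bigr).
\]
The theorem follows.
\end{proof}

\begin{coro}\label{coro:moments}
In any congruence family and for $k\ge2$, the limit inferior of the average of
$|\Sel_2(J_f)|^k$ is at least
\[
  2^{\,k^2/(4a-2)-O(k\log k)} .
\]
\end{coro}

\begin{proof}
Keep only the $f$ with $s(f)=r$, where $r=\lfloor k/(2a-1)\rfloor$. For this
value, $kr-(a-\frac12)r^2=k^2/(4a-2)-O(1)$.
\end{proof}

\begin{thm}\label{thm:rigid}
Suppose that for each $r\ge0$ the condition $s(f)=r$ has a density in every
congruence family, and that this density does not depend on the family. Then it
equals $\rho_r$.
\end{thm}

\begin{proof}
Call the common density $\mu_r$. By \eqref{eq:markov}, $\sum\mu_r=1$. Fix $r$ and
$\eps$, and apply Theorem~\ref{thm:walk} to $\cF$ with $m=1$. Consider
\[
  \Phi(f)=\sum_{p\in\Pi_1(f)}\bigl(\mathbf 1_{s(f_p)=r}-P(s(f),r)\bigr).
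\]
We have $|\Phi(f)|\le N_1$ for all $f$, and $|\Phi(f)|\le\eps N_1$ outside a set
of upper density $\eps$.

For $p\in\Pi_1$, the $f$ for which $p$ is special form a congruence family, of
density $\kappa_p\ge\kappa$. Its image under $f\mapsto f_p$ is again a congruence
family. Applying the hypothesis to both families shows that $\Phi$ has average
\[
  \Bigl(\mu_r-\sum_{i}\mu_iP(i,r)\Bigr)\sum_{p\in\Pi_1}\kappa_p .
\]
So the first factor has absolute value at most $2\eps/\kappa$. As $\eps$ is
arbitrary, $\mu_r=\sum_i\mu_iP(i,r)$ for all $r$.

By induction on $r$, these equations give $\mu_rP(r,r+1)=\mu_{r+1}P(r+1,r)$, that
is,
\[
  \mu_{r+1}=\frac{2}{2^{r+1}-1}\,\mu_r .
\]
The probability distribution \eqref{eq:PR} satisfies the same recursion, so
$\mu_r=\rho_r$.
\end{proof}

\subsection{Other base fields}

Let $K$ be a number field of degree $e$. Following Bhargava, Shankar and Wang
\cite{BSW2}, order the elliptic curves $y^2=x^3+Ax+B$ over $K$ by the height of
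$(A,B)$ in the weighted projective space $\mathbb P(4,6)$. We use two facts from
\cite[\S\S2 and 5]{BSW2}.
\begin{itemize}
\item The number of curves of height less than $X$ has order $X^{10}$. They are
  counted as lattice points, so that conditions on the reduction at finitely many
  primes hold with the product of the local densities.
\item In a large family, the average sizes of $\Sel_2$ and $\Sel_4$ are $3$ and
  $7$. A family defined by congruence conditions is \emph{large} if, at all but
  finitely many $v$, it allows every curve with $\ord_v\Delta\le1$.
\end{itemize}

\begin{lemma}\label{lemma:tailK}
The elliptic curves over $K$ for which some prime of norm greater than $Y$ is not
mild have upper density $O(1/Y)$.
\end{lemma}

\begin{proof}
A curve of height less than $X$ has an integral model in which all conjugates of
$A$ and $B$ are bounded by $T^2$ and $T^3$ respectively, where
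$T^{5e}\asymp X^{10}$. We count the pairs $(A,B)$ in this box such that
$D=4A^3+27B^2$ is non-zero and divisible by $\gp^2$ for some prime with
$N\gp>Y$. We may assume that $A\ne0$ and $\gp\nmid6$.

Suppose that $N\gp\le T^{2e}$. Either $\gp$ divides both $A$ and $B$, or $B$ lies
in one of at most two classes modulo $\gp^2$ determined by $A$. This gives
$O(T^{5e}/N\gp^2+T^{2e})$ pairs. The sum over $\gp$ is $O(T^{5e}/Y+T^{4e})$.

Suppose that $N\gp>T^{2e}$. The ideal $D\gp^{-2}$ has norm $O(T^{2e})$, so $D$
lies in one of $O(T^{2e})$ classes modulo squares. Fix this class and fix $A$.
Then $\beta=9B+\sqrt{3D}$ is an algebraic integer in a fixed field of degree at
most $2e$. It divides $12A^3$, its conjugates are $O(T^3)$, and it determines $B$
through $18B=\beta-12A^3/\beta$.

There are $T^{o(1)}$ choices for the ideal $(\beta)$. Each has $(\log T)^{O(1)}$
generators of the required size, because the minimum of the logarithmic unit
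lattice is bounded below in terms of the degree. So this case contributes
$T^{4e+o(1)}$ pairs.
\end{proof}

The proof below pairs each curve with a twist of the opposite parity. Over $\QQ$
this was done in \cite{BS2} with the twist by $-1$. Twisting by a special prime
works over any field.

\begin{thm}\label{thm:fields}
Let $K$ be a number field. When elliptic curves over $K$ are ordered by height,
those with finite $2^\infty$-Selmer group, and hence those of rank zero, have
positive lower density.
\end{thm}

\begin{proof}
Fix a prime $v_0\nmid6$. The curves with good reduction at $v_0$ and
$E(K_{v_0})[2]=0$ have a density $\delta>0$. By Lemma~\ref{lemma:tailK} there is
a finite set $S$, containing $v_0$ and the places above $6\infty$, such that the
curves with a non-mild place outside $S$ have upper density at most $\delta/4$.

By Dirichlet's theorem for ray classes, there is a prime $(\pi)\notin S$ with
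$\pi$ a square in $K_v$ for all $v\in S$. It is special with density at least
$(1-1/N(\pi))/2\ge2/5$.

Let $\cG$ be the family of curves that satisfy the condition at $v_0$, are mild
outside $S$, and are special at $\pi$. It is large, and its lower density is at
least $2\delta/5-\delta/4>0$. The map $E\mapsto E^\pi$ is a bijection from $\cG$
onto another large family, and it multiplies all heights by $N(\pi)^{1/2}$. Put
$\nu(E)=|\Sel_4(E)|-|\Sel_2(E)|$. Then $\nu(E)+\nu(E^\pi)$ has average $8$ on
$\cG$.

These curves have no $K$-rational $2$-torsion, so
$\Sel_{2^k}(E)=\Sel_{2^\infty}(E)[2^k]$. Let $c(E)$ be the corank of
$\Sel_{2^\infty}(E)$. Then $\nu(E)\ge4^{c(E)}-2^{c(E)}$. Since the Cassels--Tate
pairing is alternating, $c(E)\equiv\dim\Sel_2(E)\pmod 2$.

By Proposition~\ref{prop:step}, $c(E)$ and $c(E^\pi)$ have opposite parity. So
$\nu(E)+\nu(E^\pi)$ is always at least $2$, and it is at least $2+12$ unless one
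of the two coranks is zero. As the average is $8$, one of them is zero for a set
of $E$ of lower density at least $1/2$ in $\cG$. This proves the theorem.
\end{proof}

\section{Examples}\label{s:examples}

\begin{exm}
Let $g=1$, so that $a=5$ and $\cF$ is the family of all elliptic curves over
$\QQ$. The usual height $\max(4|c_2|^3,27c_3^2)$ is within a constant factor of
$H(f)^6$, so Theorem~\ref{thm:density} and Corollary~\ref{coro:moments} hold for
it too. They compare with the conjecture of \cite{PR} as follows.
\[
\begin{array}{lll}
 & \text{lower bound} & \text{conjectured order}\\[3pt]
\text{density of Selmer rank }r\quad & 2^{-9r^2/2-O(r\log r)}\quad & 2^{-r(r-1)/2}\\[3pt]
k\text{-th moment of }|\Sel_2| & 2^{k^2/18-O(k\log k)} & 2^{k(k+1)/2}
\end{array}
\]
\end{exm}

\begin{exm}
Again let $g=1$, and put $A_f=\QQ[x]/(f)$. By Lemma~\ref{lemma:tail}, the
irreducible $f\in\cF$ with square-free discriminant have a density $\delta>0$.
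For them $\ZZ[x]/(f)$ is the maximal order, so \cite[Theorem 2.16]{BPT} applies
and gives $\dim\Cl(A_f)[2]\le s(f)$.

Apply Theorem~\ref{thm:walk} to $\cF$ with $\eps=\delta/2$ and $m=r+s_0+1$. At
least half of these $f$ have $s(f)\le s_0$ and a twist $f_d$ of Selmer rank $r$,
with $d$ bounded in terms of $r$. The cubic field does not change under twisting.
Hence there is an absolute constant $s_0$ such that, for every $r$, a positive
proportion of elliptic curves over $\QQ$ satisfies
\[
  s(f)=r\qquad\text{and}\qquad\dim\Cl(A_f)[2]\le s_0 .
\]
In \cite[\S4]{BPT} the class group bounds are seen to fail for a few twists that
violate the local hypotheses. We conclude that, without those hypotheses, the
upper bound fails by an arbitrarily large amount on a set of positive lower
density.
\end{exm}

\end{document}
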